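\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Inn}{\overline{\mathrm{Inn}}_0}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\C}{\mathbb C}
\newcommand{\vep}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title[The Ramsey property for exact C*-algebras]{The Ramsey property for exact C*-algebras and the universal minimal flow of $\Aut(\OO_n)$}
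\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal minimal flow of the automorphism group of the Cuntz algebra $\OO_n$, $2\le n\le\infty$, is its state space, and we give the corresponding formula for every Kirchberg algebra. The combinatorial counterpart is a factorization theorem for colorings of embeddings of exact C*-algebras, where the color is determined by a state. Both results are derived from the Ramsey property of complex matrices.
\end{abstract}

\maketitle

\section*{Introduction}

A Ramsey theorem can be read as the computation of an invariant. It tells which feature of a small object still decides its color after one passes to a well chosen copy of a larger object. Barto\v{s}ov\'a, Lopez-Abad, Lupini and Mbombo \cite{BLLM} call this invariant a \emph{Ramsey factor}, and they find it for matrices and Grassmannians with two devices. The first is to code the colored objects equivariantly by objects whose Ramsey theorem is known. The second is to obtain the factor as an orbit space of an \emph{extremely amenable} group, that is, a group with a fixed point in every continuous action on a nonempty compact space. In this paper we apply both devices to C*-algebras. By the Kechris-Pestov-Todorcevic correspondence \cite{KPT,MT}, the problem has a dynamical form: to determine the \emph{universal minimal flow} $M(G)$ of the automorphism group $G$.

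For noncommutative C*-algebras the basic result is due to Eagle, Farah, Hart, Kadets, Kalashnyk and Lupini \cite{EFH}. Matrix algebras have the approximate Ramsey property, and the automorphism groups of UHF algebras are extremely amenable; see also the survey \cite{Vig}. Nothing of this sort can hold for the Cuntz algebras, since a state fixed by all automorphisms would be a trace. If one forgets the product, the picture is clearer. Exact operator systems with a distinguished state have the approximate Ramsey property, and the universal minimal flow of the automorphism group of the noncommutative Poulsen simplex is its space of scalar states \cite{BLLM3}, in analogy with the classical Poulsen simplex \cite{BLLM2}. The proofs there produce completely positive maps, which are not multiplicative. As far as we know, it has been open whether exact C*-algebras satisfy a Ramsey theorem, and whether $M(\Aut(\OO_n))$ is even metrizable, for any $n$.

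We solve both problems. We show that a coloring of the embeddings of an exact C*-algebra $A$ into $\OO_2$ is determined, on a suitable copy of any larger exact algebra, by a continuous function on the state space $S(A)$. Hence exact C*-algebras have the approximate Ramsey property: with no added structure for non-unital embeddings, and with a distinguished state for unital ones. On the dynamical side we prove that
\[
M(\Aut(\OO_n))=S(\OO_n)\qquad(2\le n\le\infty).
\]
More generally, $M(\Aut(C))=S(C)\times M(\Aut(C)/\Inn(C))$ for every unital Kirchberg algebra $C$, where $\Inn(C)$ is the closure of the inner automorphisms given by unitaries homotopic to $1$. The universal coefficient theorem is not assumed.

The proofs rest on a characterization of nuclearity: $A$ is nuclear exactly when the identity component of the unitary group of $A\otimes\KK$ is extremely amenable in the norm topology. For $A=\C$ this goes back to Gromov and Milman \cite{GM}. The closest results for general algebras are Ozawa's theorem that the isometries of a properly infinite nuclear algebra form a right amenable semigroup \cite{Oz}, and the work of Alekseev, Schmidt and Thom on amenable unitary groups \cite{AST}. We borrow several ideas. The column isometries of Lemma \ref{column} appear in \cite{Oz}, where they are attributed to Kishimoto-Sakai and Sato. The shift along a homotopy in Proposition \ref{shift} is familiar from Voiculescu's work \cite{Voi} and from stable uniqueness theorems \cite{DE}. Theorem \ref{homog} is a uniform and relative form of the homogeneity lemmas of \cite{FKK,KOS}. Passing from an extremely amenable stabilizer to the universal minimal flow is the strategy of \cite{KPT,MNT}.

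Here is the plan. In Section \ref{s1} we code unitaries over a nuclear algebra by isometric scalar matrices, and we prove the characterization of nuclearity (Theorem \ref{stable}). In Section \ref{s2} we state the factorization theorem and the formula for the flows (Theorems \ref{factor} and \ref{umf}). Their proofs occupy Section \ref{s3}, where we show that the stabilizer of a pure state is extremely amenable and identify its orbit spaces. An appendix treats the special case of the Cuntz algebras.

\section{Complex matrices and unitaries over nuclear C*-algebras}\label{s1}

Given a C*-algebra $D$, let $D^+$ be the algebra obtained by adjoining a new unit, even if $D$ has one, and let $\chi:D^+\to\C$ be the character with kernel $D$. We write $U(D)$ for the group of unitaries in $1+D$, with the norm metric. When $D$ is unital we identify it with the usual unitary group. Its identity component $U_0(D)$ is generated by the exponentials $e^{ih}$ with $h=h^*\in D$. The algebra of compact operators on $\ell_2$ is denoted by $\KK$, and $D$ is \emph{stable} when $D\cong D\otimes\KK$.

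\begin{definition}[Colorings]
Let $M$ be a pseudo-metric space and $(K,d_K)$ a compact metric space. A \emph{$K$-coloring} of $M$ is a $1$-Lipschitz map $c:M\to K$. When $K=[0,1]$ we call it a \emph{continuous coloring}. We say that $c$ \emph{$\vep$-stabilizes} on $F\subseteq M$ if $c(F)$ has diameter at most $\vep$.
\end{definition}

A group $G$ with a compatible left invariant metric is extremely amenable if and only if for every continuous coloring $c$ of $G$, every finite $F\subseteq G$ and every $\vep>0$ there is $g\in G$ such that $c$ $\vep$-stabilizes on $gF$. See \cite[Theorem 2.1.11]{Pes} and \cite[Section 3]{BLLM}.

\subsection{Ramsey properties of colorings of isometric matrices}
Let $\mathcal E_{N,\ell}$ be the set of complex $N\times\ell$ matrices $T$ with $T^*T=1$, with the operator norm metric. The only Ramsey theorem that we take for granted is the approximate Ramsey property of Hilbert spaces. It comes from \cite{GM}, and it is contained in the case $p=2$ of \cite[Section 3]{BLLM}.

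\begin{theorem}\label{hilbert}
For every $\ell$ and $\vep>0$ there is $N$ such that every continuous coloring of $\mathcal E_{N,\ell}$ $\vep$-stabilizes on $T\cdot U(\ell)$ for some $T\in\mathcal E_{N,\ell}$.
\end{theorem}

\subsection{Ramsey properties of colorings of stable unitary groups}

\begin{theorem}[Colorings of unitaries over a nuclear algebra]\label{stable}
For a C*-algebra $A$ the following are equivalent.
\begin{enumerate}[i)]
\item $A$ is nuclear.
\item $U_0(A\otimes\KK)$ is extremely amenable.
\item $U_0(A\otimes\KK)$ is amenable.
\end{enumerate}
\end{theorem}

The quotient of $U((A\otimes\KK)^+)$ by $U_0(A\otimes\KK)$ is the abelian group $\mathbb T\times K_1(A)$. So the unitary group of $(A\otimes\KK)^+$ is amenable in norm for every nuclear $A$, as \cite[Conjecture 1.1]{AST} predicts. The proof of Theorem \ref{stable} needs two preliminary facts.

\begin{lemma}\label{column}
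Let $B$ be a unital nuclear C*-algebra, $F\subseteq U(B)$ finite and $\delta>0$. There are $n$, a column $x\in M_{n,1}(B)$ with $x^*x=1$, and scalar matrices $\sigma_u\in U(n)$ such that $\|\sigma_ux-xu\|\le\delta$ for every $u\in F$.
\end{lemma}

\begin{proof}
Choose unital completely positive maps $\alpha:B\to M_r$ and $\beta:M_r\to B$ such that $\|\beta(\alpha(u))-u\|\le\delta^2/2$ for $u\in F$. The matrix $(\beta(e_{ij}))_{i,j}$ is positive, so there are $b_{li}\in B$, $1\le l,i\le r$, with $\beta(e_{ij})=\sum_l b_{li}^*b_{lj}$. Thus the column $x_0$ with entries $b_{li}$ satisfies $x_0^*(y\otimes1_r)x_0=\beta(y)$ for $y\in M_r$. In particular $x_0^*x_0=1$.

Let $n:=2r^2$, and let $x$ be $x_0$ followed by $r^2$ zeros. Let $\sigma_u\in U(n)$ have the contraction $\alpha(u)\otimes 1_r$ as its upper left corner. Then $x^*\sigma_ux=\beta(\alpha(u))$, and
\[
\|\sigma_ux-xu\|^2=\|2-u^*x^*\sigma_ux-x^*\sigma_u^*xu\|\le2\|x^*\sigma_ux-u\|\le\delta^2.\qedhere
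\]
\end{proof}

For a scalar matrix $T$ we write $\wh T:=1\oplus T$, where $1$ is a block of size one. The next proposition turns right multiplication by a unitary of $B$ into conjugation by a scalar matrix.

\begin{proposition}\label{shift}
Let $B$ be a unital nuclear C*-algebra, $F\subseteq U_0(B)$ finite and $\delta>0$. There are $\ell$, a unitary $W\in U_0(M_{1+\ell}(B))$ and matrices $\tau_u\in U(\ell)$ such that
\[
\|\wh\tau_u\,W\,\wh\tau_u^{\,*}-W(u\oplus1_\ell)\|\le5\delta\qquad\text{for every }u\in F.
\]
\end{proposition}

\begin{proof}
Choose $m$ and, for each $u\in F$, unitaries $1=u_0,u_1,\dots,u_m=u$ with $\|u_j-u_{j-1}\|\le\delta$. Apply Lemma \ref{column} to the set of all these unitaries, and put
\[
\ell:=mn,\qquad \tau_u:=\sigma_{u_1}\oplus\dots\oplus\sigma_{u_m},\qquad X:=1\oplus x\oplus\dots\oplus x\in M_{1+\ell,1+m}(B).
\]
Then $X^*X=1$, so $p:=XX^*$ is a projection. Let $S\in U(1+m)$ be the cyclic shift given by $Se_0=e_m$ and $Se_j=e_{j-1}$ for $1\le j\le m$. Define
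\[
W:=XSX^*+1-p.
\]
This is a unitary of finite order, so it lies in $U_0(M_{1+\ell}(B))$.

Fix $u\in F$, and set $\tau:=\wh\tau_u$, $\tilde u:=u\oplus1_\ell$,
\[
\Delta:=\diag(u_0,u_1,\dots,u_m),\qquad \Delta':=\diag(u_m,u_1,\dots,u_m).
\]
The matrices $\tau$, $\tilde u$, $X$, $\Delta$ and $\Delta'$ are block diagonal with matching blocks. Hence
\[
\|\tau X-X\Delta\|\le\delta,\qquad \|\tilde u\tau X-X\Delta'\|\le\delta .
\]
The first inequality gives $\|p\tau-\tau p\|\le2\delta$. The second gives $\|X^*\tilde u\tau-\Delta'X^*\|\le\delta$. We also have $\|S\Delta'-\Delta S\|\le\delta$ and $(1-p)\tilde u=1-p$. Writing $\approx_t$ for distance at most $t$, we obtain
\begin{align*}
W\tilde u\tau=XSX^*\tilde u\tau+(1-p)\tau
&\approx_\delta XS\Delta'X^*+(1-p)\tau\approx_\delta X\Delta SX^*+(1-p)\tau\\
&\approx_\delta \tau XSX^*+(1-p)\tau\approx_{2\delta}\tau W.
\end{align*}
Now multiply by $\tau^*$ on the right.
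\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
{\it i)}$\Rightarrow${\it ii)} Fix a continuous coloring $c$ of $U_0(A\otimes\KK)$, a finite subset $F$ of this group and $\delta>0$. The union of the groups $U_0(M_r(A))$ is dense, so we may suppose that $F\subseteq U_0(M_r(A))$. After replacing $A$ by $M_r(A)$ we may suppose that $r=1$.

Apply Proposition \ref{shift} to $B:=A^+$, $F$ and $\delta$, and let $N$ be given by Theorem \ref{hilbert} for $\ell$ and $\delta$. Each $T\in\mathcal E_{N,\ell}$ defines an isometric group homomorphism
\[
j_T:U(M_{1+\ell}(B))\to U(M_{1+N}(B)),\qquad j_T(y):=1+\wh T(y-1)\wh T^*.
\]
Applying $\chi$ entrywise, put
\[
\Phi(T):=\chi(j_T(W))^*\,j_T(W)\in 1+M_{1+N}(A).
\]
Replacing $W$ by a path from $1$ to $W$ shows that $\Phi(T)\in U_0(M_{1+N}(A))\subseteq U_0(A\otimes\KK)$. Since $\|W-1\|\le2$, the map $T\mapsto j_T(W)$ is $4$-Lipschitz, and so $\Phi$ is $8$-Lipschitz.

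The coding $\Phi$ is almost equivariant. Indeed, $j_T(u\oplus1_\ell)=u\oplus1_N$ and $j_{T\tau_u}(W)=j_T(\wh\tau_uW\wh\tau_u^{\,*})$. Therefore $j_{T\tau_u}(W)\approx_{5\delta}j_T(W)(u\oplus1_N)$. As $\chi(u)=1$, also $\chi(j_{T\tau_u}(W))\approx_{5\delta}\chi(j_T(W))$. Thus, in $U_0(A\otimes\KK)$,
\begin{equation}\label{equiv}
\|\Phi(T\tau_u)-\Phi(T)u\|\le10\delta\qquad(T\in\mathcal E_{N,\ell},\ u\in F).
\end{equation}
By the choice of $N$ there is $T$ such that $\frac18\,c\circ\Phi$ $\delta$-stabilizes on $T\cdot U(\ell)$. By \eqref{equiv}, $c$ $28\delta$-stabilizes on $\Phi(T)F$.

{\it ii)}$\Rightarrow${\it iii)} is clear. {\it iii)}$\Rightarrow${\it i)} is the usual averaging argument, as in \cite[Section 2]{Oz}. Let $D:=A\otimes\KK\subseteq B(H)$ be in its universal representation. The unital completely positive maps $\Theta:B(H)\to B(H)$ that fix the commutant $D'$ pointwise form a compact convex set in the point-ultraweak topology. The group $U_0(D)$ acts on it continuously and affinely by $\Theta\mapsto\Ad u\circ\Theta$. A fixed point is a conditional expectation onto $D'$. So $D'$ and $D^{**}=D''$ are injective. Hence $D$ is nuclear \cite[Section 9.3]{BO}, and so is $A$.
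\end{proof}

\section{Exact C*-algebras and Kirchberg algebras}\label{s2}

A \emph{Kirchberg algebra} is a separable, nuclear, simple, purely infinite C*-algebra; the Cuntz algebras are the first examples. For unital separable $A$ and $B$, let $\Emb(A,B)$ be the set of unital injective $*$-homomorphisms from $A$ to $B$, with the topology of pointwise norm convergence. A finite set $\mathbf a\subseteq A$ defines the pseudo-metric
\[
d_{\mathbf a}(\eta,\eta'):=\max_{a\in\mathbf a}\|\eta(a)-\eta'(a)\|,
\]
which is a compatible metric when $\mathbf a$ generates $A$. The state space $S(A)$ always carries the weak* topology. The role of $\OO_2$ is explained by the following result \cite[Theorems 2.8 and 1.13]{KP}.

\begin{theorem}[Kirchberg, Kirchberg-Phillips]\label{kp}
Let $A$ be a unital separable exact C*-algebra. Then $\Emb(A,\OO_2)$ is nonempty. Given $\eta,\eta'\in\Emb(A,\OO_2)$, a finite $\mathbf a\subseteq A$ and $\vep>0$, there is $u\in U(\OO_2)$ with $d_{\mathbf a}(\Ad u\circ\eta,\eta')\le\vep$.
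\end{theorem}

\subsection{The statements. Ramsey factors}

\subsubsection{Embeddings}
Fix a pure state $\varphi$ of $\OO_2$. Every $\eta\in\Emb(A,\OO_2)$ induces the state $\varphi\circ\eta$ of $A$. This state is the Ramsey factor.

\begin{theorem}[Factorization of colorings of embeddings]\label{factor}
Let $A$ be a unital separable exact C*-algebra, $\mathbf a\subseteq A$ finite, and $c$ a $K$-coloring of $(\Emb(A,\OO_2),d_{\mathbf a})$. There is a continuous map $\wh c:S(A)\to K$ with the following property. For every unital separable exact $B$, every $s\in S(B)$, every compact $P\subseteq\Emb(A,B)$ and every $\vep>0$ there is $\gamma\in\Emb(B,\OO_2)$ such that $\varphi\circ\gamma=s$ and
\[
d_K\bigl(c(\gamma\circ\eta),\,\wh c(s\circ\eta)\bigr)\le\vep\qquad\text{for every }\eta\in P.
\]
\end{theorem}

Since $\OO_2$ is exact and finitely generated, the next corollary gives the approximate Ramsey property, as formulated in \cite{MT}, for two classes of finitely generated exact C*-algebras.

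\begin{corollary}[Ramsey theorem for exact C*-algebras]\label{arp}
Let $A$ and $B$ be separable exact C*-algebras, $\mathbf a\subseteq A$ finite and $\vep>0$. Embeddings of $A$ are given the pseudo-metric $d_{\mathbf a}$.
\begin{enumerate}[a)]
\item Suppose that $A$ and $B$ are unital and have distinguished states, and let ``embedding'' mean unital state preserving injective $*$-homomorphism. For every compact set $P$ of embeddings of $A$ into $B$, every continuous coloring of the embeddings of $A$ into $(\OO_2,\varphi)$ $\vep$-stabilizes on $\gamma\circ P$ for some embedding $\gamma$ of $B$ into $(\OO_2,\varphi)$.
\item The same holds for arbitrary $A$ and $B$, without states, when ``embedding'' means injective $*$-homomorphism.
\end{enumerate}
\end{corollary}

\begin{proof}
{\it a)}: Extend the coloring to a continuous coloring of $\Emb(A,\OO_2)$, and apply Theorem \ref{factor} with $\vep/2$ and the distinguished state $s$ of $B$. The state $s\circ\eta$ is the same for all $\eta\in P$. {\it b)}: Color each $\eta\in\Emb(A^+,\OO_2)$ by the color of its restriction to $A$. Then apply Theorem \ref{factor} with $\vep/2$ to $B^+$, its state $\chi$, and the unital extensions of the members of $P$.
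\end{proof}

\subsubsection{Universal minimal flows}
A \emph{$G$-flow} is a nonempty compact Hausdorff space with a continuous action of $G$, and it is \emph{minimal} when all orbits are dense. Up to isomorphism, $M(G)$ is the only minimal $G$-flow with a continuous equivariant map into every $G$-flow. For a separable C*-algebra $C$, the group $\Aut(C)$ is Polish in the topology of pointwise norm convergence. Its subgroup
\[
\Inn(C):=\overline{\{\Ad u\,:\,u\in U_0(C)\}}
\]
is closed and normal. When $C$ is unital, $S(C)$ is an $\Aut(C)$-flow under $g\cdot\psi:=\psi\circ g^{-1}$.

\begin{theorem}[Universal minimal flows for Kirchberg algebras]\label{umf}
Let $C$ be a Kirchberg algebra, let $G$ be a closed subgroup of $\Aut(C)$ containing $\Inn(C)$, and set $Q:=G/\Inn(C)$.
\begin{enumerate}[a)]
\item If $C$ is unital, then $M(G)=S(C)\times M(Q)$ with the diagonal action. In particular, $M(\Inn(C))=S(C)$.
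\item If $C$ is not unital, then $\Inn(C)$ is extremely amenable and $M(G)=M(Q)$.
\end{enumerate}
\end{theorem}

So $M(G)$ is metrizable exactly when $M(Q)$ is. For the Cuntz algebras $Q$ is trivial, as we recall in the appendix.

\begin{corollary}\label{cuntz}
For $2\le n\le\infty$, the universal minimal flow of $\Aut(\OO_n)$ is $S(\OO_n)$. Every minimal flow of $\Aut(\OO_n)$ is metrizable and strongly proximal.
\end{corollary}

\subsubsection{Uniqueness}
No part of the state can be discarded. Given a self-adjoint contraction $a\in\mathbf a$, consider the $[-1,1]$-coloring $c(\eta):=\varphi(\eta(a))$. Taking $B=A$ and $P=\{\mathrm{id}\}$ in Theorem \ref{factor} forces $\wh c(s)=s(a)$ for all $s\in S(A)$. So the maps $\wh c$ separate the points of $S(A)$.

It does not help to drop the requirement that $\gamma$ preserves states. Let $A=\C^2$, let $a$ be a minimal projection, and let $B=\C^m$ with $m\ge3$. For every $\gamma\in\Emb(B,\OO_2)$ some minimal projection $e\in B$ has $\varphi(\gamma(e))\le1/m$. The two unital embeddings that send $a$ to $e$ and to $1-e$ then receive colors at distance at least $1-2/m$. Thus Corollary \ref{arp} {\it a)} fails without states.

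\section{The proofs: Stabilizers of pure states and their orbit spaces}\label{s3}

In this section $C$ is a unital Kirchberg algebra and $\varphi$ is a pure state of $C$. We identify $C$ with its image in the irreducible GNS representation on $H$, with cyclic unit vector $\Omega$. For a unit vector $\xi$ we write $\omega_\xi(a):=\langle a\xi,\xi\rangle$. Thus $\varphi=\omega_\Omega$ and $\Ad u\cdot\omega_\xi=\omega_{u\xi}$. Being unital, simple and infinite dimensional, $C$ contains no nonzero compact operator. We use the following published results.
\begin{enumerate}[(F1)]
\item (Kadison \cite[2.7.5 and 3.13.6]{Ped}.) A self-adjoint operator on a finite dimensional subspace of $H$ extends to a self-adjoint element of $C$ of the same norm. Moreover $\ker\varphi=\mathcal L+\mathcal L^*$, where $\mathcal L:=\{y\in C:y\Omega=0\}$.
\item (Glimm \cite[Lemma 1.4.11]{BO}.) Every state of $C$ is the weak* limit of $(\omega_{\zeta_n})_n$ for some orthonormal sequence $(\zeta_n)_n$. After a small perturbation, a state can therefore be approximated by vector states whose vectors are orthogonal to any given finite set.
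\item A nonzero hereditary subalgebra $D$ of $C$ is a Kirchberg algebra, and the inclusion induces an isomorphism $K_1(D)\to K_1(C)$ \cite{Br}. Every non-unital Kirchberg algebra is stable (Zhang; see \cite[Proposition 4.1.3]{Ror}).
\item The natural map $U(D)/U_0(D)\to K_1(D)$ is bijective when $D$ is stable, and also when $D$ is a unital Kirchberg algebra \cite{Cu}.
\end{enumerate}

\subsection{The stabilizer of a pure state}

\begin{lemma}\label{trans}
Given unit vectors $\xi,\xi'\in H$ there is $v\in U_0(C)$ with $v\xi=\xi'$ and $\|v-1\|\le\|\xi-\xi'\|$. Consequently, $\{\Ad u\cdot\varphi:u\in U_0(C)\}$ is dense in $S(C)$.
\end{lemma}

\begin{proof}
On a two dimensional subspace containing $\xi$ and $\xi'$ there is a unitary of determinant one that sends $\xi$ to $\xi'$. Its eigenvalues are $e^{\pm it}$ with $t\in[0,\pi]$, so $|e^{it}-1|=\|\xi-\xi'\|$. Write it as $e^{ik_0}$ with $k_0=k_0^*$ of norm $t$, extend $k_0$ to $k\in C$ by (F1), and take $v:=e^{ik}$. The density now follows from (F2).
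\end{proof}

\begin{proposition}\label{stab}
Let $\Gamma:=\{w\in U_0(C):w\Omega=\Omega\}$, with the norm topology.
\begin{enumerate}[a)]
\item $\Gamma$ is extremely amenable.
\item $\varphi$ is the only state of $C$ fixed by $\Ad w$ for all $w\in\Gamma$.
\item $S(C)$ is a minimal $\Inn(C)$-flow.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it a)}: Consider the hereditary subalgebra $D:=\mathcal L\cap\mathcal L^*$. By (F1), for each $\xi\perp\Omega$ there is $h\in D$ with $h\xi=\xi$. So $D\neq0$, and a unit of $D$ would be the projection onto $\Omega^\perp$. This projection is not in $C$, because $C$ contains no rank one operator. By (F3), $D$ is stable and nuclear.

We check that $\Gamma=U_0(D)$. Clearly $U_0(D)\subseteq\Gamma$. If $w\in\Gamma$, then $w-1\in D$, and the class of $w$ vanishes in $K_1(C)$. By (F3) it vanishes in $K_1(D)$, and by (F4), $w\in U_0(D)$. Now Theorem \ref{stable} applies.

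{\it b)}: Let $\psi$ be a fixed state. Differentiating $t\mapsto\psi(e^{ith}ye^{-ith})$ for $h=h^*\in D$ shows that $\psi$ restricts to a bounded trace on $D$. Since $D$ is stable, this trace is zero. For $y\in\mathcal L$ we have $y^*y\in D$, so $\psi(y)=0$ by the Cauchy-Schwarz inequality. By (F1), $\psi$ vanishes on $\ker\varphi$, that is, $\psi=\varphi$.

{\it c)}: By {\it a)} and {\it b)}, every nonempty closed invariant set contains $\varphi$. By Lemma \ref{trans} it is all of $S(C)$.
\end{proof}

\subsection{Local homogeneity of vector states}
Two features of the next result matter later. The set $E$ does not depend on the vectors, and it lies inside the given subalgebra, which need not be nuclear.

\begin{theorem}\label{homog}
Let $A\subseteq C$ be a C*-subalgebra containing the unit, $F\subseteq A$ finite and $\vep>0$. There are a finite $E\subseteq A$ and $\delta>0$ with the following property. If $\xi,\xi'\in H$ are unit vectors and $|\omega_\xi(b)-\omega_{\xi'}(b)|<\delta$ for all $b\in E$, then there is $v\in U_0(C)$ such that
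\[
v\xi=\xi'\qquad\text{and}\qquad\|[v,a]\|\le\vep\ \text{ for all }a\in F.
\]
\end{theorem}

\begin{proof}
We may suppose that $F$ consists of self-adjoint contractions. It suffices to find, for each $\omega\in S(A)$, an open neighborhood $\mathcal W$ of $\omega$ such that $v$ exists whenever $\omega_\xi|_A$ and $\omega_{\xi'}|_A$ belong to $\mathcal W$. Indeed, these neighborhoods cover the compact space $S(A)$, and the Lebesgue covering lemma then provides $E$ and $\delta$. So fix $\omega$, with GNS triple $(\rho,H_\omega,\xi_\omega)$, and fix an integer $L\ge108/\vep$.

\begin{claim}\label{c1}
There are an open neighborhood $\mathcal W$ of $\omega$ and $b_0=1,b_1,\dots,b_r\in A$ with the following property. For each unit vector $\xi$ with $\omega_\xi|_A\in\mathcal W$ there is an operator $y_\xi:H_\omega\to H$, with range in the span of the vectors $b_i\xi$, such that
\[
\|y_\xi\|\le\sqrt2,\qquad y_\xi\xi_\omega=\xi,\qquad\|y_\xi^*\xi-\xi_\omega\|\le\frac1L,\qquad\|ay_\xi-y_\xi\rho(a)\|\le\frac4L\quad(a\in F).
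\]
\end{claim}

\begin{proof}[Proof of Claim:]
We use an explicit quasicentral element in the sense of \cite{Arv}. Let $Z_n$ be the span of the vectors $\rho(w)\xi_\omega$, where $w$ is a product of at most $n$ elements of $F$, and let $P_n$ be the projection onto $Z_n$. Put $e:=L^{-1}\sum_{n<L}P_n$. Then $e\xi_\omega=\xi_\omega$, and the range of $e$ lies in $Z_{L-1}$.

Let $Q_0:=P_0$ and $Q_n:=P_n-P_{n-1}$. Each $\rho(a)$, $a\in F$, is self-adjoint and maps $Z_n$ into $Z_{n+1}$, so it is tridiagonal with respect to $(Q_n)_n$. As $e=\sum_{n<L}(1-n/L)Q_n$, we get
\[
[e,\rho(a)]=\frac1L\sum_{n<L}\bigl(Q_n\rho(a)Q_{n+1}-Q_{n+1}\rho(a)Q_n\bigr),\qquad\text{so}\qquad\|[e,\rho(a)]\|\le\frac2L .
\]

Choose $b_0=1,b_1,\dots,b_r\in A$ such that the vectors $\rho(b_i)\xi_\omega$ form an orthonormal basis of $Z_L$. For a unit vector $\xi$, define $V_\xi:Z_L\to H$ by $V_\xi\rho(b_i)\xi_\omega:=b_i\xi$. The entries of $V_\xi^*V_\xi$ are the numbers $\omega_\xi(b_i^*b_j)$. Hence $V_\xi^*V_\xi\to1$ as $\omega_\xi|_A\to\omega$.

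Next let $a\in F$ and $z\in Z_{L-1}$. Write $z=\rho(b)\xi_\omega$ and $\rho(a)z=\rho(b')\xi_\omega$ with $b,b'$ in the span of the $b_i$. Then
\[
\|aV_\xi z-V_\xi\rho(a)z\|^2=\omega_\xi\bigl((ab-b')^*(ab-b')\bigr),
\]
and this tends to $\omega((ab-b')^*(ab-b'))=0$. Since $Z_{L-1}$ is finite dimensional, there is an open neighborhood $\mathcal W$ of $\omega$ such that $\omega_\xi|_A\in\mathcal W$ implies
\[
\|V_\xi^*V_\xi-1\|\le\frac1L,\qquad\|(aV_\xi-V_\xi\rho(a))P_{L-1}\|\le\frac1L\quad(a\in F).
\]
Put $y_\xi:=V_\xi e$. The first three properties are immediate. The last one follows from
\[
ay_\xi-y_\xi\rho(a)=(aV_\xi-V_\xi\rho(a))e+V_\xi[\rho(a),e].\qedhere
\]
\end{proof}

Suppose now that $\omega_\xi|_A,\omega_{\xi'}|_A\in\mathcal W$. By (F2) there is a unit vector $\zeta$ with $\omega_\zeta|_A\in\mathcal W$ that is orthogonal to all the vectors $b_i\xi$, $b_i^*\xi$, $b_i\xi'$ and $b_i^*\xi'$.

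\begin{claim}\label{c2}
There is $k=k^*\in C$ such that $\|k\xi-\zeta\|\le2/L$, $\|k\zeta-\xi\|\le2/L$, and $\|[k,a]\|\le25/L$ for all $a\in F$.
\end{claim}

\begin{proof}[Proof of Claim:]
The choice of $\zeta$ gives $y_\zeta^*\xi=y_\xi^*\zeta=0$. So, by Claim \ref{c1}, the self-adjoint operator $h:=y_\zeta y_\xi^*+y_\xi y_\zeta^*\in B(H)$ satisfies
\[
\|h\xi-\zeta\|\le\frac{\sqrt2}L,\qquad\|h\zeta-\xi\|\le\frac{\sqrt2}L,\qquad\|[h,a]\|\le\frac{16\sqrt2}{L}\le\frac{24}L\quad(a\in F).
\]
We move $h$ into $C$ by the convexity argument of \cite{Arv}. The normal surjection $C^{**}\to B(H)$ identifies $B(H)$ with a direct summand of $C^{**}$. Let $\tilde h$ be the copy of $h$ in this summand. Then $\|[\tilde h,a]\|\le24/L$ in $C^{**}$.

By Goldstine's theorem there are nets of self-adjoint elements $k_\lambda\in C$, and of elements $c_{\lambda,a}\in C$ of norm at most $24/L$, that converge weak* to $\tilde h$ and to $[\tilde h,a]$, respectively. The tuples
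\[
\bigl(([k_\lambda,a]-c_{\lambda,a})_{a\in F},\ k_\lambda\xi-h\xi,\ k_\lambda\zeta-h\zeta\bigr)
\]
converge weakly to $0$ in the Banach space $C^F\oplus H\oplus H$. By Mazur's theorem, some convex combination of them has all its entries of norm at most $1/(2L)$. The corresponding combination of the $k_\lambda$ is the required $k$.
\end{proof}

Let $v_0:=\exp(i\pi(1-k)/2)$. Both $(k-1)(\xi+\zeta)$ and $(k+1)(\xi-\zeta)$ have norm at most $4/L$. By the spectral theorem,
\[
\|v_0(\xi+\zeta)-(\xi+\zeta)\|\le\frac{2\pi}L,\qquad\|v_0(\xi-\zeta)+(\xi-\zeta)\|\le\frac{2\pi}L.
\]
Adding the two vectors gives $\|v_0\xi-\zeta\|\le2\pi/L\le7/L$. Also $\|[v_0,a]\|\le\frac\pi2\|[k,a]\|\le40/L$ for $a\in F$. After correcting $v_0$ by Lemma \ref{trans}, we obtain $v_1\in U_0(C)$ with $v_1\xi=\zeta$ and $\|[v_1,a]\|\le54/L$. The same argument gives $v_2\in U_0(C)$ with $v_2\xi'=\zeta$ and $\|[v_2,a]\|\le54/L$. Take $v:=v_2^*v_1$.
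\end{proof}

\subsection{Orbit spaces of embeddings}
Here $C=\OO_2$. Its unitary group is connected by (F4), because $K_1(\OO_2)=0$. The group $\Gamma$ acts on $\Emb(A,\OO_2)$ by $w\cdot\eta:=\Ad w\circ\eta$. This action preserves each $d_{\mathbf a}$ and the state $\varphi\circ\eta$. We show that the space of orbit closures is $S(A)$.

\begin{proposition}\label{orbits}
Let $A$ be a unital separable exact C*-algebra.
\begin{enumerate}[a)]
\item Every $s\in S(A)$ is of the form $\varphi\circ\eta$ for some $\eta\in\Emb(A,\OO_2)$.
\item For every finite $\mathbf a\subseteq A$ and $\vep>0$ there are a finite $E\subseteq A$ and $\delta>0$ with the following property. If $\eta,\eta'\in\Emb(A,\OO_2)$ and $|\varphi(\eta(b))-\varphi(\eta'(b))|<\delta$ for all $b\in E$, then $d_{\mathbf a}(w\cdot\eta,\eta')\le\vep$ for some $w\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{kp} we may regard $A$ as a unital subalgebra of $\OO_2$.

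{\it a)}: Let $F_1\subseteq F_2\subseteq\cdots$ be finite sets with dense union in $A$. Let $E_n$ and $\delta_n$ be given by Theorem \ref{homog} for $F_n$ and $2^{-n}$. Extend $s$ to a state of $\OO_2$. By (F2) there are unit vectors $\xi_n$ such that $\omega_{\xi_n}|_A\to s$ and $|\omega_{\xi_n}(b)-s(b)|<\delta_j/2$ whenever $j\le n$ and $b\in E_j$. So there are unitaries $v_n\in\OO_2$ with $v_n\xi_n=\xi_{n+1}$ and $\|[v_n,a]\|\le2^{-n}$ for $a\in F_n$.

Choose a unitary $u_1\in\OO_2$ with $u_1\Omega=\xi_1$, and put $u_{n+1}:=v_nu_n$. For $a\in F_n$ we have $\|u_{n+1}^*au_{n+1}-u_n^*au_n\|\le2^{-n}$. Hence $\eta(a):=\lim_nu_n^*au_n$ exists for all $a\in A$ and defines an embedding. It satisfies $\varphi(\eta(a))=\lim_n\omega_{\xi_n}(a)=s(a)$.

{\it b)}: Let $E$ and $\delta$ be given by Theorem \ref{homog} for $\mathbf a$ and $\vep/3$, and let $\eta,\eta'$ be as in the statement. By Theorem \ref{kp} there are unitaries $u,u'\in\OO_2$ such that, for $b\in\mathbf a\cup E$, the elements $u^*bu$ and $u'^*bu'$ are as close as we wish to $\eta(b)$ and $\eta'(b)$. We arrange that the errors are at most $\vep/3$ and that $|\omega_{u\Omega}(b)-\omega_{u'\Omega}(b)|<\delta$ for $b\in E$.

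Then there is a unitary $v\in\OO_2$ with $vu\Omega=u'\Omega$ and $\|[v,a]\|\le\vep/3$ for $a\in\mathbf a$. The unitary $w:=u'^*vu$ belongs to $\Gamma$, and for $a\in\mathbf a$,
\[
w\eta(a)w^*\approx_{\vep/3}u'^*vav^*u'\approx_{\vep/3}u'^*au'\approx_{\vep/3}\eta'(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
We argue as in \cite[Section 3]{BLLM}. The $K$-colorings of $(\Emb(A,\OO_2),d_{\mathbf a})$ form a compact space under pointwise convergence, and $\Gamma$ acts continuously on it. By Proposition \ref{stab} {\it a)}, the orbit closure of $c$ contains a $\Gamma$-invariant coloring $c_\infty$. By Proposition \ref{orbits}, the formula $\wh c(\varphi\circ\eta):=c_\infty(\eta)$ defines a uniformly continuous map on all of $S(A)$.

Given $B$, $s$, $P$ and $\vep$, use Proposition \ref{orbits} {\it a)} to choose $\gamma_0\in\Emb(B,\OO_2)$ with $\varphi\circ\gamma_0=s$. For $1$-Lipschitz maps, pointwise convergence is uniform on the compact set $\gamma_0\circ P$. So there is $w\in\Gamma$ such that
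\[
d_K\bigl(c(\Ad w\circ\gamma_0\circ\eta),\,c_\infty(\gamma_0\circ\eta)\bigr)\le\vep\qquad(\eta\in P).
\]
Put $\gamma:=\Ad w\circ\gamma_0$. Then $\varphi\circ\gamma=s$, and $c_\infty(\gamma_0\circ\eta)=\wh c(s\circ\eta)$.
\end{proof}

\subsection{Maps from the state space to an arbitrary flow}
We return to a general unital Kirchberg algebra $C$. Unitaries $u\in U_0(C)$ act on flows through $\Ad u$.

\begin{proposition}\label{maps}
Let $X$ be an $\Inn(C)$-flow. The set $Y$ of continuous equivariant maps $S(C)\to X$ is nonempty, and it is compact in the topology of uniform convergence.
\end{proposition}

\begin{proof}
The set $X^\Gamma$ of $\Gamma$-fixed points is nonempty by Proposition \ref{stab} {\it a)}. Let $\mathcal V$ be an entourage of the unique uniformity of $X$. By compactness there are a finite $F\subseteq C$ and $\vep>0$ such that $(y,g\cdot y)\in\mathcal V$ for all $y\in X$, whenever $g\in\Inn(C)$ moves each element of $F$ by at most $\vep$. Let $E$ and $\delta$ be given by Theorem \ref{homog} for $A=C$, $F$ and $\vep$.

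Suppose that $x\in X^\Gamma$, $u,u'\in U_0(C)$, and the states $u\cdot\varphi=\omega_{u\Omega}$ and $u'\cdot\varphi=\omega_{u'\Omega}$ differ by less than $\delta$ on $E$. Take $v\in U_0(C)$ with $vu\Omega=u'\Omega$ and $\|[v,a]\|\le\vep$ for $a\in F$. Then $u'^*vu\in\Gamma$, so $u'\cdot x=v\cdot(u\cdot x)$. Therefore $(u\cdot x,u'\cdot x)\in\mathcal V$.

As $\mathcal V$ was arbitrary, the map $u\cdot\varphi\mapsto u\cdot x$ is well defined and uniformly continuous, with a modulus that does not depend on $x$. By Lemma \ref{trans} it extends to a continuous map $\kappa_x:S(C)\to X$. This map commutes with $U_0(C)$, hence with $\Inn(C)$, so $\kappa_x\in Y$. Conversely, if $\kappa\in Y$, then $x:=\kappa(\varphi)\in X^\Gamma$ and $\kappa=\kappa_x$. Thus $Y$ is nonempty and equicontinuous. It is also closed, so it is compact by the Arzel\`a-Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{umf}]
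{\it a)}: A nonempty closed $G$-invariant subset of $S(C)\times M(Q)$ projects onto $M(Q)$. Each of its fibers is $\Inn(C)$-invariant, so it equals $S(C)$ by Proposition \ref{stab} {\it c)}. Hence the product is minimal.

Now let $X$ be a $G$-flow, and let $Y$ be as in Proposition \ref{maps}. The formula
\[
(g\cdot\kappa)(\psi):=g\cdot\kappa(g^{-1}\cdot\psi)
\]
defines a continuous action of $G$ on the continuous maps $S(C)\to X$, with the topology of uniform convergence. Since $\Inn(C)$ is normal, $Y$ is invariant, and $\Inn(C)$ acts trivially on it. So $Y$ is a $Q$-flow, and there is a continuous equivariant map $\lambda:M(Q)\to Y$. Then $(\psi,m)\mapsto\lambda(m)(\psi)$ is a continuous $G$-equivariant map from $S(C)\times M(Q)$ to $X$.

{\it b)}: A non-unital Kirchberg algebra $C$ is stable by (F3), so $U_0(C)$ is extremely amenable by Theorem \ref{stable}. It has a dense continuous image in $\Inn(C)$, which is therefore extremely amenable too. In any $G$-flow the points fixed by $\Inn(C)$ form a $Q$-flow, and $M(Q)$ maps into it.
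\end{proof}

\appendix
\section{The case of the Cuntz algebras}

Recall that a flow $X$ is \emph{strongly proximal} when the orbit closure of every Radon probability measure on $X$ contains a point mass.

\begin{proof}[Proof of Corollary \ref{cuntz}]
The group $K_0(\OO_n)$ is generated by the class of the unit, and $K_1(\OO_n)=0$ \cite{Cu}. So every automorphism acts trivially on $K$-theory. The algebra $\OO_n$ satisfies the universal coefficient theorem, and the Ext terms vanish because $K_1(\OO_n)=0$. Hence every automorphism has the $KK$-class of the identity. Unital endomorphisms of a unital Kirchberg algebra with the same $KK$-class are approximately unitarily equivalent \cite[Theorem 4.1.1]{Ph}, and $U(\OO_n)$ is connected by (F4). Thus $\Aut(\OO_n)=\Inn(\OO_n)$, and Theorem \ref{umf} gives $M(\Aut(\OO_n))=S(\OO_n)$.

The orbit closure of a probability measure on $S(\OO_n)$ contains a $\Gamma$-invariant measure $\nu$, by Proposition \ref{stab} {\it a)}. The barycenter of $\nu$ is $\varphi$, by Proposition \ref{stab} {\it b)}. Since $\varphi$ is an extreme point, $\nu$ is the point mass at $\varphi$. So $S(\OO_n)$ is strongly proximal. It is also metrizable, and both properties pass to its factors, which are all the minimal flows.
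\end{proof}

\end{document}
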